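\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black,linktocpage=true]{hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HBM}{H^{\mathrm{BM}}}
\newcommand{\CZhat}{\widehat{\mathcal{C}}_\Z}
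\newcommand{\gPL}{g_{\mathrm{PL}}}
\newcommand{\dtw}{d_{\mathrm{tw}}}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Tors}{Tors}

\title{Torsion in the piecewise linear concordance group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the homology concordance group of knots in homology spheres, taken modulo knots in $S^3$, contains $(\Z/2)^\infty$. We also construct amphichiral knots in $S^3$ whose non-involutive knot Floer complexes have order two up to local equivalence.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The cone on a knot in $S^3$ is a piecewise linear (PL) disk in the 4-ball. In the 1960s, Zeeman \cite{Zeeman} conjectured that the boundary of a contractible 4-manifold may contain a knot which bounds no PL disk, and Akbulut \cite{Akbulut} confirmed this in 1991. Matsumoto \cite[Problem~1.31]{Kirby} asked whether a disk can always be found if one is free to choose the homology ball. His question is conveniently phrased in terms of a group. Consider pairs $(Y,K)$, where $K$ is an oriented knot in an integer homology sphere $Y$ which bounds a smooth integer homology ball. Up to smooth concordance in homology cobordisms, these form the \emph{homology concordance group} $\CZhat$. Write $\cC_\Z\subset \CZhat$ for the image of the classical concordance group $\cC$. A knot bounds a PL disk in some homology ball exactly when it vanishes in $\CZhat/\cC_\Z$, and this quotient is called the \emph{PL concordance group}.

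In 2016, Levine \cite{Levine} used Heegaard Floer homology to prove that $\CZhat/\cC_\Z$ is non-trivial. Hom, Levine and Lidman \cite{HLL} then showed that it is infinitely generated and has elements of infinite order. Zhou \cite{Zhou} found a $\Z^\infty$ subgroup, and Dai, Hom, Stoffregen and Truong \cite{DHSTknot} found a $\Z^\infty$ summand. Hom, Stoffregen and Zhou \cite{HSZ} showed that the genus of a PL surface can be forced to be arbitrarily large. Much of this work rests on the dual knot surgery formula of Hedden and Levine \cite{HeddenLevine}.

These results do not decide whether $\CZhat/\cC_\Z$ has torsion, and to our knowledge no non-zero element of finite order has been found. There are natural candidates. A pair $(Y,K)$ is \emph{negative amphichiral} if some diffeomorphism of the pair reverses the orientations of both $Y$ and $K$, and such a pair has order at most two. The difficulty is to see that it is non-zero. Homomorphisms to $\Z$ vanish on it. The Seifert form, which detects 2-torsion in $\cC$, is of no use, since every Seifert form is realized in $S^3$. Moreover, negative amphichiral knots in $S^3$ are slice in rational homology balls, by work of Kawauchi \cite{Kawauchi} and of Di Prisa, Lee and \c{S}avk \cite{DLS}. If the same held in all homology spheres, then the obstructions used in the previous paragraph would vanish on every candidate.

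We show here that it does not hold, and that the PL concordance group has a great deal of torsion.

\begin{thm}\label{thm:main}
The group $\CZhat/\cC_\Z$ contains a subgroup isomorphic to $(\Z/2)^\infty$. More precisely, there are negative amphichiral pairs $(M_i,K_i)\in\CZhat$, for $i\ge 1$, with the following properties:
\begin{enumerate}
\item No non-empty sum of distinct pairs $(M_i,K_i)$ bounds a PL disk in a rational homology ball.
\item The least genus of a PL surface bounded by $K_i$, over all rational homology balls bounded by $M_i$, tends to infinity with $i$.
\end{enumerate}
\end{thm}

Part (2) may be compared with Miller's amphichiral knots in $S^3$ of large smooth 4-genus \cite{Miller}, which of course bound PL disks. Our methods do not show that the subgroup is a summand, and they say nothing about torsion of other orders.

The proof borrows the Hopf link device with which Hendricks, Hom, Stoffregen and Zemke \cite{HHSZ} obtained their involutive dual knot formula. They take a connected sum with a Hopf link and apply the Manolescu--Ozsv\'ath link surgery formula \cite{MO}. They then replace the resulting expanded model by a small one, filling in the missing maps by using that certain complexes have homology of rank one. We sum a Hopf link onto each of many components of a link. This turns $1/k$ surgeries on those components, for all $k$ at once, into integer surgeries on one fixed link. A filling argument then produces a small model which depends only on the linking matrix. Unlike the small model of \cite{HHSZ}, ours is correct only up to a power of $U$, but this power is independent of the framings. The small model is a version of N\'emethi's lattice complex \cite{Nemethi}. For plumbing trees, the lattice complex was related to the link surgery formula by Ozsv\'ath, Stipsicz and Szab\'o \cite{OSS}, whose cubical point of view we use, and Zemke \cite{ZemLattice} proved that it computes $\HF^-$ exactly.

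The outcome is that the correction terms of surgeries on our knots are, up to bounded error, minimax values of a quadratic form plus a large periodic function. The periodic function can be prescribed almost arbitrarily. We choose it to be compatible with an orientation-reversing symmetry of order \emph{four}; see Remark~\ref{rem:order-four} for the role of the order.

\subsection{Local equivalence classes of knots in $S^3$}

Knot Floer homology gives a homomorphism from $\cC$ to the group of local equivalence classes of complexes over $\bF[\mathscr{U},\mathscr{V}]$. This equivalence relation is also known as stable equivalence or $\nu^+$-equivalence \cite{HomSurvey,KimPark,ZemSums}. Write $\cC_{\nu^+}$ for the image of the homomorphism. The invariants $\tau$, $\varepsilon$, $\Upsilon$ and $V_0$ all factor through $\cC_{\nu^+}$.

Groups of local equivalence classes can contain 2-torsion for purely algebraic reasons; see the self-dual $\iota$-complex in \cite[Section~2]{DHSTcob}. If one retains the knot involution, the figure-eight knot gives a class of order two. We are not aware of an earlier example of torsion in $\cC_{\nu^+}$ itself, where every negative amphichiral knot is trivial. Call a knot \emph{positive amphichiral} if it is preserved, together with its orientation, by an orientation-reversing diffeomorphism of $S^3$.

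\begin{thm}\label{thm:S3}
There are positive amphichiral knots $J\subset S^3$ with $V_0(J)$ arbitrarily large. Consequently, $\cC_{\nu^+}$ contains a subgroup isomorphic to $(\Z/2)^\infty$.
\end{thm}

These knots satisfy $\tau=\varepsilon=0$ and $\Upsilon\equiv 0$. We do not know whether they have finite order in $\cC$.

\subsection{Organization}
Section~\ref{sec:background} contains an obstruction to PL surfaces of small genus, together with the algebra and point-set topology that we need. In Section~\ref{sec:expanded} we write the link surgery formula as a complex indexed by the cubes of a lattice. In Section~\ref{sec:small} we build the small model and deduce an estimate for correction terms. In Section~\ref{sec:links} we construct symmetric surgery diagrams with a prescribed small model. Theorems~\ref{thm:main} and~\ref{thm:S3} are proved in Section~\ref{sec:proofs}.

\section{Background}\label{sec:background}

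We work over $\bF=\Z/2$. We normalize gradings so that $\HF^-(S^3)=\bF[U]$ is generated in degree $0$. For an integer homology sphere $Y$, the correction term $d(Y)$ of \cite{OSAbs} is then the largest degree of a homogeneous non-torsion element of $\HF^-(Y)$.

\subsection{Correction terms and the PL genus}

For $(Y,K)\in \CZhat$, let $\gPL(Y,K)$ be the least genus of a smooth, connected, oriented surface joining a knot in $S^3$ to $K$ inside a rational homology cobordism from $S^3$ to $Y$. This is also the least genus of a PL surface bounded by $K$ in a rational homology ball. Indeed, one passes from a PL surface to a cobordism by deleting a neighborhood of an arc in the surface through its cone points, and one passes back by coning. The function $\gPL$ is well defined on $\CZhat$ and vanishes on $\cC_\Z$. Summing cobordisms along arcs shows that it is subadditive.

Ni and Wu \cite[Proposition~1.6]{NiWu} proved that a knot $J\subset S^3$, with mirror $\bar J$, satisfies
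\begin{equation}\label{eq:NiWu}
d(S^3_{-1/m}(J))=2V_0(\bar J)\quad\text{for all } m\ge 1.
\end{equation}
Following an idea of Hom, Levine and Lidman \cite{HLL}, we measure the failure of this formula for a knot $K$ in an integer homology sphere $Y$ by
\[
\theta(Y,K)=d(Y_{-1/3}(K))-d(Y_{-1}(K)).
\]
We will always view $Y_{-1/m}(K)$ as the result of $-1$ surgery on each of $m$ Seifert-framed parallel copies of $K$.

To relate $\theta$ to $\gPL$ we use the twisted correction terms of Behrens and Golla \cite{BG}. These are numbers $\dtw(N,\frt)$, defined for a closed, connected, oriented 3-manifold $N$ with a torsion $\Spin^c$ structure $\frt$. They are additive under connected sum and equal to $d$ for rational homology spheres. If $(N,\frt)$ bounds a negative semidefinite $\Spin^c$ 4-manifold $(Z,\frs)$, then \cite[Theorem~1.1]{BG} states that
\begin{equation}\label{eq:BG}
c_1(\frs)^2+b_2^-(Z)\le 4\dtw(N,\frt)+2b_1(N).
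\end{equation}

\begin{lem}\label{lem:genus}
For each $g\ge 0$ there is a constant $c(g)$ such that $|\theta(Y,K)|\le c(g)$ whenever $\gPL(Y,K)=g$.
\end{lem}

\begin{proof}
Let $F$ be a genus $g$ surface from $J\subset S^3$ to $K$ in a rational homology cobordism $W$. Since $H_2(W;\Q)=0$, the Seifert framings of $J$ and $K$ extend to a normal framing of $F$. Use it to take $m$ parallel copies of $F$.

Glue to $W$ the trace of the surgery on the $m$ copies of $K$. At the other end, glue on the trace of the surgery on the $m$ copies of $J$, with its orientation reversed. This gives a cobordism $X$ from $S^3_{-1/m}(J)$ to $Y_{-1/m}(K)$. The two traces provide an orthogonal basis $e_1,\dots,e_m,e_1',\dots,e_m'$ of $H_2(X;\Q)$, with $e_i^2=-1$ and $(e_i')^2=1$. The copies of $F$ close up to disjoint genus $g$ surfaces $F_i$ in the classes $e_i-e_i'$, which have square zero. Choose $\frs\in\Spin^c(X)$ so that $c_1(\frs)$ evaluates to $1$ on every $e_i$ and $e_i'$. It then evaluates to $0$ on every $F_i$.

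Remove from $X$ the tubular neighborhoods $F_i\times D^2$, and then neighborhoods of $m+1$ arcs joining the boundary components. We obtain a 4-manifold $Z$ with
\[
\d Z=Y_{-1/m}(K)\;\#\;{-S^3_{-1/m}(J)}\;\#^m\,(\Sigma_g\times S^1),
\]
and $\frs$ is torsion on $\d Z$. The classes $[F_i]$ span a subspace of $H_2(X;\Q)$ which is its own orthogonal complement, so the intersection form of $Z$ is zero. Hence \eqref{eq:BG} applies to both $Z$ and $-Z$, with left-hand side zero. The manifold $\Sigma_g\times S^1$ has a unique torsion $\Spin^c$ structure and has an orientation-reversing diffeomorphism. Therefore
\[
\big|d(Y_{-1/m}(K))-d(S^3_{-1/m}(J))\big|\le m\big(\dtw(\Sigma_g\times S^1)+g+\tfrac12\big).
\]
Now take $m=1$ and $m=3$, and apply \eqref{eq:NiWu}.
\end{proof}

\subsection{Modules with one tower}\label{sec:towers}

All $\bF[U]$-modules below are graded, with $U$ of degree $-2$, and all maps are homogeneous. Modules need not be finitely generated. We say that $M$ \emph{has one tower} if $M/\Tors\cong\bF[U]$, and we then write $d(M)$ for the degree of the generator of this quotient.

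Suppose that $F\colon M'\to M$ is a map of modules with one tower which is non-zero modulo torsion. It induces multiplication by $U^{\ord F}$ on $\bF[U]$, where
\begin{equation}\label{eq:ord}
2\ord F=d(M)-d(M')-\deg F.
\end{equation}
The number $\ord F$ is non-negative and additive under composition.

\begin{define}
A map of $\bF[U]$-modules is a \emph{$C$-isomorphism} if its kernel and cokernel are annihilated by $U^C$.
\end{define}

If $F\colon M'\to M$ is a $C$-isomorphism, then $M'/\Tors$ and $M/\Tors$ embed in each other. So if either module has one tower then both do, and $\ord F\le C$. We will also use the following observation. If $M_1\to M_2\to M_3$ is exact, $U^aM_1=0$ and $U^bM_3=0$, then $U^{a+b}M_2=0$.

\subsection{Superlevel sets}

Write $\HBM_*$ for Borel--Moore homology with coefficients in $\bF$; see \cite[Chapter~V]{Bredon}. It is functorial for proper maps and invariant under proper homotopy. A closed subset $A\subset X$ gives a long exact sequence whose relative term is $\HBM_*(X\setminus A)$. We have $\HBM_*(X\times[0,1))=0$ and $\HBM_{j+1}(X\times\R)\cong\HBM_j(X)$. For a locally finite cell complex, $\HBM_*$ is computed by possibly infinite cellular chains.

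Given a continuous function $g$ on a real affine space, set $X_a=\{g\ge a\}$ and
\[
\cS(g)=\bigoplus_{a\in 2\Z}\ \bigoplus_{j\ge0}\HBM_j(X_a).
\]
We place $\HBM_j(X_a)$ in degree $a+j$, and let $U$ act by the inclusions $X_a\subset X_{a-2}$. Define
\[
D(g)=\sup\{a\in 2\Z : \HBM_*(X_a)\text{ contains a non-torsion element}\}.
\]
If $\cS(g)$ has one tower and the domain of $g$ has dimension at most $N$, then
\begin{equation}\label{eq:D-vs-d}
0\le d(\cS(g))-D(g)\le N.
\end{equation}
The number $D(g)$ is a minimax value, of the kind used by Viterbo \cite{Viterbo} for generating functions. We need two of its properties. The first eliminates Lagrange multipliers.

\begin{lem}\label{lem:multiplier}
Suppose that $G(u,y)=g(u)+2\,y\cdot B(u)$, where $y\in\R^k$ and $B$ is an affine map onto $\R^k$. Then $D(G)=D(g|_{B^{-1}(0)})$.
\end{lem}

\begin{proof}
The set $\{G\ge a\}$ contains $\{B=0,\ g\ge a\}\times\R^k$ as a closed subset. The complement is homeomorphic to $\{B\ne 0,\ G=a\}\times[0,\infty)$, by the map $(u,y,\sigma)\mapsto(u,y+\sigma B(u))$, so its Borel--Moore homology vanishes. We obtain isomorphisms
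\[
\HBM_j(\{B=0,\ g\ge a\})\cong \HBM_{j+k}(\{G\ge a\}),
\]
and these commute with $U$.
\end{proof}

\begin{lem}\label{lem:minimax}
Let $g$ be a continuous function on $\R^p\times\R^q$ such that $g(u,v)-|u-u_0|^2+|v-v_0|^2$ is bounded, for some $u_0$ and $v_0$. Let $a\in2\Z$.
\begin{enumerate}
\item If $g\ge a$ on the graph of a continuous map $\R^p\to\R^q$, then $D(g)\ge a$.
\item Suppose that $\Phi\colon\R^q\to\R^p$ is continuous and that $|\Phi(v)|\le c|v|+c'$ for constants $c<1$ and $c'$. If $g<a$ on the graph of $\Phi$, then $D(g)<a$.
\end{enumerate}
\end{lem}

\begin{proof}
After a translation, we may assume that $u_0=v_0=0$. For $b>0$, the set $Z_b=\{|v|^2\le|u|^2+b\}$ is a disk bundle over $\R^p$, and the projection $\pi(u,v)=u$ is a proper homotopy equivalence on it. Each $X_a$ lies in some $Z_b$, and each $Z_b$ lies in some $X_{a'}$. So a class in $\HBM_*(X_a)$ is non-torsion if and only if its image under $\pi_*$ is non-zero. The fundamental class of the graph now proves (1).

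For (2), consider $\pi_\sigma(u,v)=u-\sigma\Phi(v)$ for $\sigma\in[0,1]$. On $Z_b$ we have $|\pi_\sigma(u,v)|\ge(1-c)|u|-c\sqrt b-c'$, so this is a proper homotopy. The set $\pi_1(X_a)$ is closed and does not contain $0$, so it misses an open ball. Restriction to an open ball is an isomorphism on $\HBM_*(\R^p)$. Hence $\pi_*=(\pi_1)_*$ vanishes on $\HBM_*(X_a)$.
\end{proof}

\section{An expanded model for surgeries on a link}\label{sec:expanded}

In this section we recall the link surgery formula, and isolate the features of it which do not depend on the framing. Fix an oriented link $L=L_1\cup\dots\cup L_N$ in $S^3$, and a basic system $\cH$ of Heegaard diagrams for $L$ in the sense of \cite{MO}. Here and in Section~\ref{sec:small}, a \emph{uniform} constant is one which depends only on $L$ and $\cH$.

\subsection{The link surgery formula}

Let $\Lambda$ be the linking matrix of an integral framing of $L$, and assume that $\det\Lambda=\pm1$. Choose $\kappa\in\Z^N$ with $\kappa_i\equiv\Lambda_{ii}\pmod 2$, and set
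\[
G(w)=w^T\Lambda w+\kappa\cdot w\in 2\Z\qquad (w\in\Z^N).
\]
The formula
\[
\mathbf s(w)_i=(\Lambda w)_i+\tfrac12\Big(\kappa_i+\sum_j\Lambda_{ij}\Big)
\]
defines a bijection from $\Z^N$ to the set $\mathbb H(L)=\prod_i\big(\Z+\frac12\lk(L_i,L-L_i)\big)$ of Alexander gradings.

A \emph{cube} is a set $\Box=w+[0,1]^I\subset\R^N$, where $w\in\Z^N$ and $I\subset\{1,\dots,N\}$. Let $L_I$ be the sublink indexed by $I$. In the notation of \cite{MO}, we associate to $\Box$ the generalized Floer complex
\[
A(\Box)=\mathfrak A^-\big(\cH^{L_I},\psi^{L-L_I}(\mathbf s(w))\big),\qquad\text{where}\qquad \psi^{M}(\mathbf s)_i=s_i-\tfrac12\lk(L_i,M).
\]
The link surgery complex is the product $\bX=\prod_\Box A(\Box)$. Its differential is a sum of maps $\Phi^{\vec M}$ over oriented sublinks $\vec M$ of $L_I$. The map $\Phi^{\vec M}$ deletes the components of $M$, and adds to $\mathbf s$ the columns of $\Lambda$ indexed by the negatively oriented ones. In other words, the differential sends $A(\Box)$ into the sum of the $A(\Box')$ over the faces $\Box'$ of $\Box$, including $\Box$ itself. So any union of cubes $E$ determines a subcomplex
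\[
\bX(E)=\prod_{\Box\subset E}A(\Box).
\]

The complex $\bX$ has a relative $\Z$-grading. We replace each complex by the direct sum of its homogeneous parts, each of which is still a direct product over cubes. The ground ring has variables $U_1,\dots,U_N$, which act identically on the homology of each $A(\Box)$ and of each complex in the theorem below. We set $U=U_1$.

For a sublink $L'\subset L$, an \emph{$L'$-plane} is an affine subspace $E\subset\R^N$ obtained by assigning integer values to the coordinates of $L-L'$. Write $Y=S^3_\Lambda(L)$, write $Y'$ for the surgery on $L'$, and write $W$ for the 2-handle cobordism from $Y'$ to $Y$.

\begin{thm}[{\cite[Theorem~1.1, Section~9 and Theorem~14.3]{MO}}]\label{thm:MO}
Suppose that $Y$ and $Y'$ are integer homology spheres. There is a bijection $E\mapsto\frt_E$ from $L'$-planes to $\Spin^c(W)$. For each $E$ there are isomorphisms of relatively graded $\bF[U]$-modules
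\[
H_*(\bX(E))\cong\HF^-(Y')\qquad\text{and}\qquad H_*(\bX)\cong\HF^-(Y),
\]
under which the inclusion $\bX(E)\subset\bX$ induces the cobordism map $F_{W,\frt_E}$.
\end{thm}

\subsection{Uniform bounds}

If $\Box'$ is a codimension one face of $\Box$, then the component $A(\Box)\to A(\Box')$ of the differential is a chain map of degree $-1$. We call the induced map on homology a \emph{facet map}.

\begin{lem}\label{lem:cubes}
The complexes $A(\Box)$ have the following properties:
\begin{enumerate}
\item Up to grading shift, the modules $H_*(A(\Box))$ belong to a finite list of finitely generated $\bF[U]$-modules, which is independent of $\Lambda$ and $\kappa$.
\item Every facet map becomes an isomorphism when $U$ is inverted. For each direction of $\Box$, one of the two facet maps in that direction is a $C_1$-isomorphism, where $C_1$ is uniform.
\item The grading of $\bX$ can be normalized so that, for each vertex $w$, the module $H_*(A(w))$ is a copy of $\bF[U]$ generated in degree $G(w)$.
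\end{enumerate}
In particular, each $H_*(A(\Box))$ has one tower.
\end{lem}

\begin{proof}
The complex $\mathfrak A^-(\cH^{L_I},\mathbf s)$ is freely generated over $\bF[U_1,\dots,U_N]$ by the finitely many intersection points $\mathbf x$ of a fixed Heegaard diagram. Choose an integer $b$ which exceeds the absolute values of all their Alexander gradings $A_i(\mathbf x)$, for all $I$. The complex does not change as $s_i$ varies in $[b,\infty)$, or as it varies in $(-\infty,-b]$. This gives (1).

The map $\Phi^{\pm L_i}$ is the composite of the inclusion
\[
\mathbf x\mapsto U_i^{\max(\pm(A_i(\mathbf x)-s_i),\,0)}\,\mathbf x
\]
with a homotopy equivalence coming from Heegaard moves. The cokernel of the inclusion is annihilated by a power of $U_i$, and it is annihilated by $U_i^b$ if $\pm s_i\ge0$. This gives (2).

At a vertex the sublink is empty, so the homology is $\HF^-(S^3)$. Let $w'$ be obtained from $w$ by adding $1$ to the $i$th coordinate. The edge from $w$ to $w'$ carries the large surgery complex of the knot $L_i$ in Alexander grading
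\[
s=(\Lambda w)_i+\tfrac12(\kappa_i+\Lambda_{ii})=\tfrac12\big(G(w')-G(w)\big).
\]
Its facet maps to $w$ and $w'$ are the usual maps $v$ and $h$, which act on towers by $U^{V_s}$ and $U^{V_s+s}$. Both have degree $-1$ in $\bX$. So the degree of the generator at $w'$ exceeds that of the generator at $w$ by $2s$, which gives (3).
\end{proof}

We use the normalization in (3) from now on. Write $G(\Box)$ for the minimum of $G$ over the vertices of $\Box$. For a homogeneous cycle $z\in\bX(\Box)$, define $\langle z\rangle\in\bF$ to be $1$ if the class of $z$ is non-torsion, and $0$ otherwise.

\begin{lem}\label{lem:stable}
There is a uniform constant $C_2$ such that the following hold for every cube $\Box$:
\begin{enumerate}
\item $d(H_*(A(\Box)))\le G(\Box)+\dim\Box$.
\item For each face $\Box'\subset\Box$, the inclusion $\bX(\Box')\subset\bX(\Box)$ becomes a quasi-isomorphism when $U$ is inverted. Hence $\langle z\rangle$ is additive, vanishes in odd degrees, and is unchanged by multiplying by $U$ or by enlarging the cube.
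\item In each degree $k\le G(\Box)-C_2$, a cycle $z\in\bX(\Box)$ with $\langle z\rangle=0$ is a boundary. If such a $k$ is even, there is a cycle of degree $k$ with $\langle z\rangle=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Composing facet maps from $\Box$ down to a vertex where $G$ is minimal gives (1).

For (2), it is enough to treat $\Box=\Box'\times[0,1]$ with $\Box'$ at one end. Filter $\bX(\Box)/\bX(\Box')$ by the dimension of the faces $F$ of $\Box'$. The graded pieces are sums of cones of the maps from $A(F\times[0,1])$ to the complex at the other end. These are acyclic once $U$ is inverted, by Lemma~\ref{lem:cubes}(2). Comparing with a vertex, we see that $U^{-1}H_*(\bX(\Box))$ is a copy of $\bF[U,U^{-1}]$ in even degrees. The claims about $\langle z\rangle$ follow.

For (3), compose facet maps which are $C_1$-isomorphisms until a vertex is reached. This shows that $d(H_*(A(\Box)))\ge G(\Box)-2NC_1$. By Lemma~\ref{lem:cubes}(1), there is therefore a uniform $C'$ such that the cone of $A(\Box)\to U^{-1}A(\Box)$ has no homology in degrees at most $G(\Box)-C'$. Every face $\Box'$ of $\Box$ has $G(\Box')\ge G(\Box)$, so the same is true of the cone of $\bX(\Box)\to U^{-1}\bX(\Box)$. Take $C_2=C'+1$.
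\end{proof}

\section{The small model}\label{sec:small}

We now discard everything in $\bX$ except for the function $G$. Each of the two steps changes the homology by a $C$-isomorphism, for a uniform $C$. Throughout, $E$ denotes an $L'$-plane for some sublink $L'$, possibly $\R^N$ itself.

\subsection{The lattice complex}

Let $\bL=\prod_\Box\bF[U]\cdot[\Box]$, with the product again taken in each degree. We set
\[
\deg[\Box]=G(\Box)+\dim\Box,\qquad \d[\Box]=\sum_{\Box'}U^{(G(\Box')-G(\Box))/2}\,[\Box'],
\]
where the sum is over codimension one faces. Subcomplexes $\bL(E)$ and $\bL(\Box)$ are defined as before.

\begin{prop}\label{prop:lattice}
There is a homogeneous $\bF[U]$-linear chain map $\Psi\colon\bL\to\bX$ with $\Psi[\Box]\in\bX(\Box)$ for every cube. For a uniform constant $C$, it induces a $C$-isomorphism $H_*(\bL(E))\to H_*(\bX(E))$ for every $E$.
\end{prop}

\begin{proof}
Fix an integer $R$ with $2R\ge C_2+N$. We construct $\Psi$, of degree $-2R$, by induction on the dimension of cubes. By the choice of $R$, Lemma~\ref{lem:stable}(3) applies to $\bX(\Box)$ in all degrees up to and including $\deg[\Box]-2R$.

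For a vertex $w$, let $\Psi[w]$ be a cycle in $A(w)$ of degree $G(w)-2R$ with $\langle\Psi[w]\rangle=1$. Suppose that $\Psi$ has been defined, as a chain map, on cubes of dimension less than $j$. For a $j$-cube $\Box$, the element $\Psi(\d[\Box])$ is a cycle in $\bX(\Box)$. Set
\[
o(\Box)=\langle\Psi(\d[\Box])\rangle.
\]
If $o(\Box)=0$, then this cycle is a boundary in $\bX(\Box)$, and we take $\Psi[\Box]$ to be a primitive.

When $j=1$, we have $o(\Box)=1+1=0$. When $j$ is even, the cycle has odd degree, so again $o(\Box)=0$. Suppose that $j\ge3$ is odd. For a $(j+1)$-cube $\Box^+$, applying $\langle\,\cdot\,\rangle$ to the identity $\Psi(\d\d[\Box^+])=0$ shows that $o$ sums to zero over the facets of $\Box^+$. So $o$ is a cellular $j$-cocycle on $\R^N$, and therefore $o=\delta o'$ for some $(j-1)$-cochain $o'$. For each $(j-1)$-cube $\Box'$, the degree of $\Psi[\Box']$ is even. Hence we may add to $\Psi[\Box']$ a cycle $z\in\bX(\Box')$ of the same degree with $\langle z\rangle=o'(\Box')$. The map $\Psi$ remains a chain map on cubes of dimension less than $j$, and the new cocycle $o$ is zero. This completes the induction. Each cube is a face of finitely many others, so $\Psi$ extends to the direct product.

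Let $\Psi_\Box\colon\bF[U]\cdot[\Box]\to H_*(A(\Box))$ be induced by the component of $\Psi[\Box]$ in $A(\Box)$. Invert $U$ for a moment. The map $\bL(\Box)\to\bX(\Box)$ is then a quasi-isomorphism, because the inclusion of a vertex is a quasi-isomorphism on both sides. By induction on dimension and the five lemma, $\Psi_\Box$ becomes an isomorphism.

It follows that $\Psi_\Box[\Box]$ is non-torsion. By Lemma~\ref{lem:stable}(1), its degree is at least $d(H_*(A(\Box)))-2R$. By Lemma~\ref{lem:cubes}(1), the torsion of $H_*(A(\Box))$ is annihilated by a uniform power of $U$. Thus $\Psi_\Box$ is injective, and its cokernel is annihilated by a uniform power $U^{C'}$.

Finally, filter the cone of $\bL(E)\to\bX(E)$ by the dimension of cubes. There are at most $N+1$ graded pieces, and the homology of each is a product of cokernels of maps $\Psi_\Box$. So the homology of the cone is annihilated by $U^{(N+1)C'}$.
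\end{proof}

\subsection{Passing to superlevel sets}

Let $\beta$ be the 1-periodic function on $\R$ with $\beta(u)=u(1-u)$ for $u\in[0,1]$. The function $u^2+\beta(u)$ is affine between consecutive integers, and equals $u^2$ at the integers. We extend $G$ to $\R^N$ by
\begin{equation}\label{eq:extension}
G(w)=w^T\Lambda w+\kappa\cdot w+\sum_i\Lambda_{ii}\,\beta(w_i).
\end{equation}
On each cube, $G$ is affine in each variable separately. Its minimum over the cube is therefore $G(\Box)$.

Let $X_a=\{G\ge a\}$, and let $Q_a\subset X_a$ be the union of the cubes with $G(\Box)\ge a$. Regard $U^k[\Box]$ as the cell $\Box$ of $Q_{G(\Box)-2k}$. This identifies
\[
H_*(\bL(E))=\bigoplus_{a\in2\Z}\HBM_*(Q_a\cap E),
\]
with $U$ acting by inclusions.

\begin{prop}\label{prop:superlevel}
For a uniform constant $C$, the map $H_*(\bL(E))\to\cS(G|_E)$ induced by the inclusions $Q_a\subset X_a$ is a $C$-isomorphism.
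\end{prop}

\begin{proof}
Put $C_3=2\sum_{i\ne j}|\Lambda_{ij}|$. This is uniform, since it involves only linking numbers. Write $\Box^\circ$ for the open cell of a cube. We claim that
\begin{equation}\label{eq:open-cell}
\HBM_*(X_a\cap\Box^\circ)=0\qquad\text{if } a>G(\Box)+C_3.
\end{equation}
We argue by induction on $\dim\Box$. For each direction $i$ of $\Box$, the partial derivative $\d_iG$ varies by at most $2\sum_{j\ne i}|\Lambda_{ij}|$ over $\Box$. If each of these derivatives vanishes somewhere on $\Box$, then $G$ varies by at most $C_3$, and $X_a\cap\Box$ is empty. This includes the case of a vertex.

Otherwise we may write $\Box=\Box'\times[0,1]$, with $G$ strictly increasing in the last coordinate. Then $G(\Box')=G(\Box)$. The set $X_a\cap\Box^\circ$ contains the closed subset $(X_a\cap(\Box')^\circ)\times(0,1)$, whose homology vanishes by induction. The complement consists of the points $(w',u)$ with $w'\in(\Box')^\circ$ and
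\[
G(w',0)<a<G(w',1),\qquad u_0(w')\le u<1,
\]
where $u_0$ is the continuous function determined by $G(w',u_0(w'))=a$. The complement is thus a product with a half-open interval, and \eqref{eq:open-cell} follows.

Now filter the pair $(X_a\cap E,Q_a\cap E)$ by adjoining to $Q_a\cap E$ the intersections of $X_a$ with the skeleta of $E$. The $j$th relative group is the product of the groups $\HBM_*(X_a\cap\Box^\circ)$ over the $j$-cubes $\Box\subset E$ with $G(\Box)<a$, and $U$ acts factor by factor. By \eqref{eq:open-cell}, the factor of $\Box$ can be non-zero only when $G(\Box)<a\le G(\Box)+C_3$. Each of these relative modules is therefore annihilated by $U^{C_3+1}$. So the relative homology of the pair is annihilated by $U^{(N+1)(C_3+1)}$.
\end{proof}

\subsection{Correction terms from the small model}

\begin{thm}\label{thm:estimate}
For every oriented link $L\subset S^3$ there is a constant $C(L)$ with the following property. Suppose that $\Lambda$ is a framing of $L$ and $L'$ is a sublink, such that $Y$ and $Y'$ are integer homology spheres and the cobordism $W$ from $Y'$ to $Y$ has intersection form $\langle-1\rangle^{\oplus k}$. Define $G$ by \eqref{eq:extension}. Then
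\[
\Big|\big(d(Y)-d(Y')\big)-\big(D(G)-\sup_E D(G|_E)\big)\Big|\le C(L),
\]
where $E$ ranges over the $L'$-planes.
\end{thm}

\begin{proof}
The cobordism $W$ is negative definite and has $b_1=0$. Hence each map $F_{W,\frt}$ is non-zero modulo torsion \cite[proof of Theorem~9.6]{OSAbs}. Its degree is $(c_1(\frt)^2+k)/4$, and the maximum of this over all $\frt$ is $0$. By \eqref{eq:ord},
\begin{equation}\label{eq:min-ord}
d(Y)-d(Y')=\min_E\,2\ord F_{W,\frt_E}.
\end{equation}
Theorem~\ref{thm:MO} and Propositions~\ref{prop:lattice} and~\ref{prop:superlevel} give, for each $E$, a commutative diagram
\[
\begin{tikzcd}
\HF^-(Y')\ar[d,"F_{W,\frt_E}"'] & H_*(\bL(E))\ar[l]\ar[r]\ar[d] & \cS(G|_E)\ar[d,"i_E"]\\
\HF^-(Y) & H_*(\bL)\ar[l]\ar[r] & \cS(G),
\end{tikzcd}
\]
in which $i_E$ is induced by inclusion and has degree $0$. The horizontal maps are $C$-isomorphisms for a uniform $C$. So all six modules have one tower, and $|\ord F_{W,\frt_E}-\ord i_E|\le 2C$. By \eqref{eq:ord} and \eqref{eq:D-vs-d}, the number $2\ord i_E$ is within $N$ of $D(G)-D(G|_E)$. Substituting into \eqref{eq:min-ord} proves the theorem, with $C(L)=4C+N$.
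\end{proof}

\subsection{An example}

The function
\[
p(u)=u^2-u+\beta(u)
\]
will appear for each component with framing $\pm1$. It is non-negative, vanishes on $[0,1]$, and differs from $(u-\frac12)^2$ by a bounded amount.

Let $K$ be the unknotted closure of the 2-braid $\sigma_1^{-1}$, with framing $-1$. Let $\eta_1$ be the braid axis and $\eta_2$ a meridian of $K$, both with framing $0$. Sum a Hopf link onto each $\eta_i$, and give the new components framings $-n$ and $4n$, where $n>0$ is even. Surgery on this link gives $Y=S^3_{-1}(T_{2,-2n-1})$, and omitting $K$ gives $Y'=S^3$.

Take $\kappa$ to be $1$ on $K$ and $0$ on the other components, and let $t$ be the coordinate of $K$. The coordinates of the $\eta_i$ are Lagrange multipliers, and Lemma~\ref{lem:multiplier} reduces $G$ to
\[
-p(t)+n\big(4\beta(t)-\beta(2t)\big)=-p(t)+2n\operatorname{dist}(t,\Z).
\]
The superlevel sets are compact, so $D(G)$ is the maximum value $n$. Similarly, $\sup_E D(G|_E)=0$. This agrees with \eqref{eq:NiWu}, which gives $d(Y)=2V_0(T_{2,2n+1})=n$.

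\section{Symmetric surgery diagrams}\label{sec:links}

In the example above, twisting contributed a periodic function to the small model. In this section we show that almost any periodic function arises in this way, and that the surgery diagram can be chosen to be amphichiral.

\subsection{Approximating periodic functions}

Write points of $\R^5$ as $z=(x_0,x_1,x_2,x_3,s)$, and let $\bT=\R^5/\Z^5$.

\begin{define}
A \emph{balanced list} is a finite collection of pairs $(\ell_e,r_e)\in\Z^5\times\Q$ such that $\sum_e r_e(\ell_e\cdot z)^2=0$ for all $z\in\R^5$. Its \emph{potential} is the function
\[
h(z)=\sum_e r_e\,\beta(\ell_e\cdot z)
\]
on $\bT$.
\end{define}

\begin{lem}\label{lem:approx}
Let $\chi\colon\bT\to\R$ be continuous, with $\chi(-z)=\chi(z)$ and $\chi(0)=0$. Then $\chi$ is a uniform limit of potentials of balanced lists.
\end{lem}

\begin{proof}
The potentials form a rational vector space, so their uniform closure $\mathcal V$ is a real vector space. For $\ell\in\Z^5$ and $k\ge1$, the pairs $(\ell,1)$ and $(k\ell,-k^{-2})$ form a balanced list. Letting $k\to\infty$ shows that $\beta(\ell\cdot z)\in\mathcal V$. The Fourier series of $\beta$ and its M\"obius inversion are
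\[
\beta(u)=\frac1{\pi^2}\sum_{k\ge1}\frac{1-\cos 2\pi ku}{k^2},\qquad 1-\cos2\pi u=\pi^2\sum_{k\ge1}\frac{\mathsf m(k)}{k^2}\,\beta(ku),
\]
where $\mathsf m$ is the M\"obius function. Both converge absolutely and uniformly. Thus $\mathcal V$ contains each function $1-\cos(2\pi\ell\cdot z)$, and hence every even trigonometric polynomial which vanishes at $0$. By the Stone--Weierstrass theorem, it contains $\chi$.
\end{proof}

\subsection{The links}\label{sec:construction}

Define a linear map of order four by
\[
T(x_0,x_1,x_2,x_3,s)=(x_3,x_0,x_1,x_2,s).
\]
Fix a balanced list $(\ell_e,r_e)$ with potential $h$. For $\alpha=(e,i)$ with $i\in\Z/4$, put $\ell_\alpha=T^i\ell_e$ and $r_\alpha=(-1)^ir_e$. The pairs $(\ell_\alpha,r_\alpha)$ again form a balanced list, with potential
\begin{equation}\label{eq:f}
f=\sum_{i=0}^3(-1)^i\,h\circ T^{-i}.
\end{equation}
We index the entries of a vector $\ell$ by $0,\dots,4$.

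Let $\rho$ be the diffeomorphism $(a,b,c)\mapsto(-b,a,-c)$ of $S^3=\R^3\cup\{\infty\}$. It has order four, reverses orientation, and acts freely away from the vertical axis. Fix a sign $\epsilon$. If $\epsilon=-1$, let $K$ be the vertical axis together with $\infty$. If $\epsilon=+1$, let $K$ be the unit circle in the horizontal plane. In either case $\rho K=\epsilon K$ as oriented knots.

\begin{lem}\label{lem:link}
There is a $\rho$-invariant link consisting of $K$, curves $\gamma_j$ for $j\in\Z/4$, and curves $\eta_\alpha$, with the following properties:
\begin{enumerate}
\item Up to orientation, $\rho\gamma_j=\gamma_{j+1}$ and $\rho\eta_{(e,i)}=\eta_{(e,i+1)}$. The curves $\gamma_j$ form an unlink.
\item $\lk(\eta_\alpha,\gamma_j)=\ell_{\alpha,j}$ and $\lk(\eta_\alpha,K)=2\ell_{\alpha,4}$. All other linking numbers are zero.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a ball which is disjoint from $K$ and from its own translates under $\rho$. Inside it, take an oriented unlink with components $\gamma_0$ and $\eta_e$. Define oriented curves
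\[
\gamma_j=\epsilon^j\rho^j\gamma_0,\qquad\eta_{(e,i)}=(-\epsilon)^i\rho^i\eta_e.
\]
We will move the curves $\eta_e$, and move their translates at the same time. Since $\rho$ negates linking numbers, we always have
\[
\lk(\eta_{(e,i)},\gamma_{j+i})=\lk(\eta_e,\gamma_j),\qquad\lk(\eta_{(e,i)},K)=\lk(\eta_e,K).
\]
So it suffices to arrange (2) for the curves $\eta_e$.

Push a finger of $\eta_e$ along an arc and across $\gamma_j$. A generic arc is disjoint from its translates. The move therefore changes $\lk(\eta_e,\gamma_j)$ by $\pm1$, with a sign of our choosing, and changes no other linking number of $\eta_e$. In this way we arrange the linking numbers with the $\gamma_j$. If $\epsilon=+1$, we then arrange the linking numbers with $K$ in the same way.

Suppose that $\epsilon=-1$. We push a finger of $\eta_e$ across the axis, at a point other than $0$ and $\infty$. At that moment $\eta_e$ also crosses $\rho^2\eta_e$, exactly once. A local model is given by the lines $a\mapsto(a,\delta,a+1)$ and $a\mapsto(-a,-\delta,a+1)$, as $\delta$ passes through $0$. After $2|\ell_{e,4}|$ such moves, $\lk(\eta_e,K)$ is correct and $\lk(\eta_e,\rho^2\eta_e)$ is even. A finger move of $\eta_e$ across $\rho^2\eta_e$ away from the axis, together with its translates, changes the latter number by $\pm2$. We use such moves to make it zero.
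\end{proof}

Take the connected sum of each $\eta_\alpha$ with a Hopf link, equivariantly. Call the new component $\mu_\alpha$, and orient it so that $\lk(\eta_\alpha,\mu_\alpha)=-1$. From now on, $n$ denotes a positive integer for which every $nr_e$ is an even integer. We give $\gamma_j$ the framing $(-1)^j$, we give $\eta_\alpha$ the framing $0$, and we give $\mu_\alpha$ the framing $nr_\alpha$. Let $Y_n$ be the result of surgery on these curves, and regard $K$ as a knot in $Y_n$. By a slam-dunk, the surgery on $\eta_\alpha\cup\mu_\alpha$ is the same as $-1/(nr_\alpha)$ surgery on $\eta_\alpha$.

The map $\rho$ reverses orientation and sends each surgery curve to a curve with the opposite framing, so it extends over the surgery solid tori. Thus $(Y_n,K)$ is negative amphichiral if $\epsilon=-1$, and positive amphichiral if $\epsilon=+1$.

\subsection{Computing the small model}

For $0\le m\le3$, define a function on $\R^4\times\R^m$ by
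\begin{equation}\label{eq:g}
g_{m,n}(x,t)=p(x_0)+p(x_2)-p(x_1)-p(x_3)-\sum_{i=1}^mp(t_i)+n\,f\Big(x,\,2\sum_{i=1}^mt_i\Big).
\end{equation}
It satisfies the hypothesis of Lemma~\ref{lem:minimax}, with $u=(x_0,x_2)$ and $v=(x_1,x_3,t)$.

\begin{prop}\label{prop:model}
Each $Y_n$ is an integer homology sphere. Let $Y_{m,n}$ denote $-1/m$ surgery on $K\subset Y_n$, with $Y_{0,n}=Y_n$. For $0\le m'<m\le3$, we have
\[
d(Y_{m,n})-d(Y_{m',n})=D(g_{m,n})-D(g_{m',n})+O(1)\qquad\text{as } n\to\infty.
\]
\end{prop}

\begin{proof}
Let $L^{(m)}$ consist of the curves $\gamma_j$, $\eta_\alpha$ and $\mu_\alpha$, together with $m$ copies of $K$ which are parallel in the $0$-framing of $S^3$. Give each copy the framing $-1$. The underlying link $L^{(m)}$ does not depend on $n$.

Let $x_j$, $y_\alpha$, $u_\alpha$ and $t_i$ be the coordinates of $\gamma_j$, $\eta_\alpha$, $\mu_\alpha$ and the copies of $K$, respectively. Put $z=(x,2\sum t_i)$. The quadratic form of the linking matrix is
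\[
\sum_j(-1)^jx_j^2-\sum_it_i^2+\sum_\alpha\big(2y_\alpha(\ell_\alpha\cdot z-u_\alpha)+nr_\alpha u_\alpha^2\big).
\]
Make the unimodular change of variables
\[
u'_\alpha=\ell_\alpha\cdot z-u_\alpha,\qquad y'_\alpha=y_\alpha-\tfrac12nr_\alpha(\ell_\alpha\cdot z+u_\alpha).
\]
The term indexed by $\alpha$ becomes $2y'_\alpha u'_\alpha+nr_\alpha(\ell_\alpha\cdot z)^2$. Since the list is balanced, the form becomes
\[
\sum_j(-1)^jx_j^2-\sum_it_i^2+2\sum_\alpha y'_\alpha u'_\alpha.
\]
So surgery on each $L^{(m)}$ is an integer homology sphere, and the cobordism from surgery on $L^{(m')}$ to surgery on $L^{(m)}$ has form $\langle-1\rangle^{\oplus(m-m')}$. The same computation, with one copy of $K$ of framing $0$, gives a degenerate form. Hence the $0$-framing of $K$ in $S^3$ is also its Seifert framing in $Y_n$, and surgery on $L^{(m)}$ is $Y_{m,n}$.

The framings of $\eta_\alpha$ and $\mu_\alpha$ are even, so we may take $\kappa\cdot w=-\sum_j(-1)^jx_j+\sum_it_i$. Then \eqref{eq:extension} reads
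\[
G=\sum_j(-1)^jp(x_j)-\sum_ip(t_i)+\sum_\alpha nr_\alpha\big(u_\alpha^2+\beta(u_\alpha)\big)+2\sum_\alpha y_\alpha(\ell_\alpha\cdot z-u_\alpha).
\]
By Lemma~\ref{lem:multiplier}, we may delete the variables $y_\alpha$ and set $u_\alpha=\ell_\alpha\cdot z$. The terms $nr_\alpha u_\alpha^2$ then sum to zero, so $D(G)=D(g_{m,n})$.

An $L^{(m')}$-plane $E$ assigns integer values to $t_{m'+1},\dots,t_m$. The same reduction and the periodicity of $f$ give
\[
D(G|_E)=D(g_{m',n})-\sum_{i>m'}p(t_i).
\]
The supremum of this over $E$ is $D(g_{m',n})$. Now apply Theorem~\ref{thm:estimate} to $L^{(m)}$.
\end{proof}

\section{Classes of order two}\label{sec:proofs}

It remains to choose the periodic function. By \eqref{eq:f}, it satisfies $f\circ T=-f$. We want it nevertheless to be positive along a surface lying over the positive definite $(x_0,x_2)$-plane.

\subsection{Preliminary constructions}

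For a continuous map $\phi\colon\R/\Z\to\R/\Z$, consider the 2-torus
\[
P=\{x_1=0,\ x_3=\tfrac12,\ s=\phi(x_0)\}\subset\bT.
\]

\begin{lem}\label{lem:bump}
Suppose that $\phi(\frac12)\ne\pm\phi(0)$. Let $\Pi\subset\bT$ be a closed set which is disjoint from $P$ and satisfies $\Pi=-\Pi=T^2\Pi$. Then there is a continuous even function $\chi\colon\bT\to[0,1]$, vanishing on $\Pi\cup\{0\}$, with the following property. If $|h-\chi|\le\frac1{16}$ everywhere and $f$ is given by \eqref{eq:f}, then
\[
f\ge\tfrac34\ \text{ on } P\qquad\text{and}\qquad f\le\tfrac14\ \text{ on }\Pi.
\]
\end{lem}

\begin{proof}
We have $TP=\{x_0=\frac12,\ x_2=0,\ s=\phi(x_1)\}$. A point of $P\cap\pm TP$ would have $x_0=\frac12$ and $x_1=0$, and therefore $\phi(\frac12)=s=\pm\phi(0)$. So $P$ is disjoint from $\pm TP$. Applying $T^{-1}$, it is also disjoint from $\pm T^{-1}P$. Thus
\[
\pm P\qquad\text{and}\qquad \Pi\cup\{0\}\cup\pm TP\cup\pm T^{-1}P
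\]
are disjoint closed sets, each invariant under $z\mapsto-z$. Choose a continuous even function $\chi\colon\bT\to[0,1]$ which is $1$ on the first set and $0$ on the second.

The function $f$ is within $\frac14$ of
\[
\chi(z)-\chi(T^{-1}z)+\chi(T^2z)-\chi(Tz).
\]
On $P$, the first term is $1$ and the second and fourth vanish, so the sum is at least $1$. On $\Pi$, the first and third terms vanish, so the sum is at most $0$.
\end{proof}

\begin{rem}\label{rem:order-four}
The projections of $P$ and $TP$ to $\R^4/\Z^4$ meet in a single point, and we separate the two tori over that point by using the coordinate $s$ contributed by the knot. If $T$ were an involution it would fix the point, and the two heights would agree. Since $T$ has order four, it instead moves the point to the intersection of the projections of $TP$ and $T^2P$.
\end{rem}

\subsection{Proof of Theorem~\ref{thm:main}}

Take
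\[
\phi(x_0)=3x_0\qquad\text{and}\qquad\Pi=\{x_0=x_2,\ s=3x_0+\tfrac12\}\subset\bT.
\]
We have $\phi(0)=0$ and $\phi(\frac12)=\frac12$. The set $\Pi$ is disjoint from $P$, and it is preserved by $z\mapsto-z$ and by $T^2$. Let $\chi$ be given by Lemma~\ref{lem:bump}. By Lemma~\ref{lem:approx}, there is a balanced list whose potential is within $\frac1{16}$ of $\chi$. Let $(Y_n,K)$ be the negative amphichiral pairs constructed from this list in Section~\ref{sec:construction}, with $\epsilon=-1$.

\begin{prop}\label{prop:theta}
As $n\to\infty$, we have $\theta(Y_n,K)\ge n/2-O(1)$.
\end{prop}

\begin{proof}
For $m=3$, consider the graph over the $(x_0,x_2)$-plane given by
\[
x_1=0,\qquad x_3=\tfrac12,\qquad t_1=t_2=t_3=\tfrac12x_0.
\]
Here $2\sum t_i=3x_0$, so the argument of $f$ in \eqref{eq:g} lies in $P$. On this graph,
\[
g_{3,n}\ge p(x_0)-3p(\tfrac12x_0)+\tfrac34n.
\]
The function $p(x_0)-3p(\frac12x_0)$ grows like $\frac14x_0^2$, so it is bounded below. Lemma~\ref{lem:minimax}(1) gives $D(g_{3,n})\ge\frac34n-O(1)$.

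For $m=1$, consider the graph over the $(x_1,x_3,t_1)$-space given by
\[
x_0=x_2=\tfrac23t_1-\tfrac16.
\]
Its slope is $2\sqrt2/3<1$. Here $2t_1=3x_0+\frac12$, so the argument of $f$ lies in $\Pi$. On this graph,
\[
g_{1,n}\le2p(\tfrac23t_1-\tfrac16)-p(t_1)+\tfrac14n.
\]
The function $2p(\frac23t_1-\frac16)-p(t_1)$ behaves like $-\frac19t_1^2$, so it is bounded above. Lemma~\ref{lem:minimax}(2) gives $D(g_{1,n})\le\frac14n+O(1)$.

The claim now follows from Proposition~\ref{prop:model}, with $m=3$ and $m'=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The manifold $Y_n\#{-Y_n}$ bounds the integer homology ball $(Y_n\setminus\operatorname{int}B^3)\times[0,1]$. Let $\xi_n\in\CZhat$ be the class of $(Y_n\#{-Y_n},K)$, with $K$ in the first summand. Both $(Y_n,K)$ and the unknot in $-Y_n$ are negative amphichiral, so their connected sum is too. Hence $2\xi_n=0$.

Since $d$ is additive, the second summand does not affect $\theta$. By Proposition~\ref{prop:theta} and Lemma~\ref{lem:genus}, we have $\gPL(\xi_n)\to\infty$. Choose $n_1<n_2<\cdots$ so that
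\[
\gPL(\xi_{n_i})>\sum_{j<i}\gPL(\xi_{n_j})\qquad\text{for all } i\ge1,
\]
and let $(M_i,K_i)$ be the pair which defines $\xi_{n_i}$. This gives (2).

Let $\xi$ be a non-empty sum of distinct classes $\xi_{n_j}$, and let $i$ be the largest index which occurs. Then $\xi_{n_i}$ is the sum of $\xi$ and some of the $\xi_{n_j}$ with $j<i$. By subadditivity,
\[
\gPL(\xi)\ge\gPL(\xi_{n_i})-\sum_{j<i}\gPL(\xi_{n_j})>0.
\]
This gives (1). In particular $\xi\notin\cC_\Z$, so the classes $\xi_{n_i}$ generate a copy of $(\Z/2)^\infty$ in $\CZhat/\cC_\Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:S3}}

For knots in $S^3$ we use a map $\phi$ of degree zero, and we arrange for the surgeries on the curves $\eta_\alpha$ to cancel in pairs when $K$ is ignored.

\begin{proof}[Proof of Theorem~\ref{thm:S3}]
Take
\[
\phi(x_0)=\tfrac14+\tfrac18\cos2\pi x_0\qquad\text{and}\qquad\Pi=\{s=0\}\subset\bT.
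\]
Then $\phi(0)=\frac38$ and $\phi(\frac12)=\frac18$, and $\phi$ takes values in $[\frac18,\frac38]$. So Lemma~\ref{lem:bump} provides a function $\chi$, which vanishes when $s=0$. Choose a balanced list $(\ell_e,r_e)$ whose potential $h_1$ is within $\frac1{32}$ of $\chi$. Let $\ell_e'$ be obtained from $\ell_e$ by setting the last entry to zero, and adjoin the pairs $(\ell'_e,-r_e)$ to the list. The new list is balanced, and its potential is
\[
h(x,s)=h_1(x,s)-h_1(x,0).
\]
This is within $\frac1{16}$ of $\chi$. Therefore $f\ge\frac34$ on $P$, and $f$ vanishes identically when $s=0$.

We build the link of Lemma~\ref{lem:link}, with $\epsilon=+1$, in the following order. First arrange the linking numbers of each $\eta_e$ with the curves $\gamma_j$. Next, let the curve $\eta'_e$ belonging to $(\ell'_e,-r_e)$ be a $0$-framed parallel of $\eta_e$. Finally, push fingers of $\eta_e$ across $K$. If $K$ is ignored, the last step is an isotopy.

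Ignoring $K$, the curves $\eta_\alpha$ thus come in pairs. The pairs cobound disjoint annuli, which miss the $\gamma_j$ and induce the $0$-framing. The two curves of a pair have surgery coefficients $\mp1/(nr_e)$. Such a pair of surgeries is an annulus twist (see \cite{Osoinach}), and it leaves a neighborhood of the annulus unchanged up to diffeomorphism rel boundary. What remains is $\pm1$ surgery on the unlink $\gamma_0\cup\dots\cup\gamma_3$. Hence $Y_n\cong S^3$, and $K$ becomes a positive amphichiral knot $J_n\subset S^3$.

The function $g_{0,n}$ does not depend on $n$. On the graph given by $x_1=0$, $x_3=\frac12$ and $t_1=\frac12\phi(x_0)$, we have $g_{1,n}\ge\frac34n$. Equation~\eqref{eq:NiWu}, Proposition~\ref{prop:model} and Lemma~\ref{lem:minimax}(1) now give
\[
2V_0(J_n)=2V_0(\bar J_n)=d(S^3_{-1}(J_n))\ge\tfrac34n-O(1).
\]

Since $J_n$ is positive amphichiral, its inverse in $\cC$ is $J_n$ with the string orientation reversed. The homotopy type of the knot Floer complex does not depend on the string orientation \cite[Section~3.5]{OSKnots}, so $J_n$ has order at most two in $\cC_{\nu^+}$. As $V_0$ depends only on the class in $\cC_{\nu^+}$ and $V_0(J_n)\to\infty$, infinitely many of these classes are distinct. They generate a copy of $(\Z/2)^\infty$.
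\end{proof}

\end{document}
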